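\documentclass{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\LL}{{\mathcal L}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}

\begin{document}

\title{Level one Hodge structures in Calabi--Yau families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Given a smooth complex projective variety $X$ of dimension $n$, call a class in $H^3(X,\Q)$ {\em invisible} if it pulls back to zero on every smooth projective surface mapping to $X$. The invisible classes form a Hodge substructure $K(X)$, which measures how far families of curves fall short of filling up the intermediate Jacobian $J^{2n-3}(X)$. In degree $2n-3$, Grothendieck's generalized Hodge conjecture (GHC) \cite{groth} asserts that $K(X)$ has no piece of level one, that is, no nonzero substructure of type $\{(2,1),(1,2)\}$. For threefolds this is the entire conjecture. It follows from the work of Bloch and Srinivas \cite{bs} when the zero cycles of $X$ are supported on a surface, for instance for uniruled threefolds and rationally connected varieties. Calabi--Yau manifolds escape their argument. The earlier results that we know for these concern particular equations, as in the papers of Bardelli \cite{bardelli} and Voisin \cite{voisin-aut}.

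We will see that the missing curves can be found as soon as a Calabi--Yau threefold is allowed to move. Suppose that $f:X\to B$ is a nonisotrivial fibration in Calabi--Yau threefolds, or a fibration in K3 surfaces with at least two moduli. We prove that every invisible class on $X$ comes from $B$ (theorem \ref{thm:total}). Nothing is assumed about the singular fibres or the Kodaira dimension of $X$. It follows that GHC holds in degree $2n-3$ for all fourfolds of this kind, and for every Calabi--Yau manifold fibred in Calabi--Yau threefolds.

There is also a consequence for the fibres. For all but countably many Calabi--Yau threefolds $Y$, we show that GHC holds with Andr\'e's motivated cycles in place of algebraic ones: the level one part of $H^3(Y)$ is the image of $H^1$ of a curve under a motivated correspondence (corollary \ref{cor:countable}). So for these threefolds, GHC follows from the Lefschetz standard conjecture. This can be compared with Andr\'e's reduction of the Hodge conjecture for Abelian varieties to the same conjecture \cite{andre}. We do not prove that this correspondence is algebraic, and we say nothing about level one pieces that exist only at an isolated point of moduli.

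The curves are taken from Noether--Lefschetz loci of surfaces in the fibres. This source of cycles is due to Voisin \cite{voisin-nl, voisin-griff}, who combined it with Green's density argument \cite[sect. 5]{chm} to show that the Griffiths group of a general nonrigid Calabi--Yau threefold is not finitely generated. What is needed here is a nonvanishing statement for an arbitrary curve in moduli and an arbitrary piece of $H^3$, including a constant one (theorem \ref{thm:cycles}). We obtain it from the Ax--Schanuel theorem. The use of that theorem to produce Hodge loci of the expected dimension goes back to Baldi--Klingler--Ullmo \cite{bku}, Eterovi\'c--Scanlon \cite{es} and Khelifa--Urbanik \cite{ku}. Its use for sections of Abelian schemes goes back to Andr\'e--Corvaja--Zannier \cite{acz}.

\section{Invisible classes}

Varieties are defined over $\C$. Cohomology and cycles have rational coefficients. A {\em curve} is smooth and connected, but not necessarily complete. A {\em Calabi--Yau threefold} is a smooth projective threefold $Y$ with trivial canonical bundle and $H^1(O_Y)=0$. Note that $H^2(O_Y)$ and $H^0(T_Y)$ then vanish as well.

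Let $X$ be smooth and projective of dimension $n$. Under Poincar\'e duality, $K(X)$ is the annihilator of
$$N^{n-2}H^{2n-3}(X)=\sum_{\Sigma\to X}\im\,[H^1(\Sigma)\to H^{2n-3}(X)],$$
where $\Sigma$ ranges over smooth projective surfaces. In degree $2n-3$, GHC says that this sum is the largest substructure of level one. The other steps of the coniveau filtration are accounted for by hard Lefschetz. Since polarizable Hodge structures are semisimple, this agrees with the formulation given above. The vanishing of $K(X)$ is equivalent to the surjectivity of the Abel--Jacobi map from algebraically trivial one-cycles to $J^{2n-3}(X)$. Pullbacks of invisible classes are clearly invisible, and $K(X)=0$ if $n\le 2$.

\begin{lemma}\label{lemma:corr}
Let $T$ be smooth and projective, and let $Z$ be a two dimensional cycle on $T\times X$. Then $Z^*\alpha=p_{T*}([Z]\cup p_X^*\alpha)$ vanishes for all $\alpha\in K(X)$.
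\end{lemma}

\begin{proof}
We can assume that $Z$ is irreducible. If $\Sigma\to Z$ is a desingularization, then $Z^*\alpha$ is obtained by pulling $\alpha$ back to $\Sigma$ and pushing it forward to $T$.
\end{proof}

\begin{lemma}\label{lemma:open}
An invisible class which vanishes on a dense Zariski open set is zero.
\end{lemma}

\begin{proof}
We can assume that $n\ge 3$. Let $h$ be a hyperplane class, and let $N=N^1H^3(X)$ be the space of classes vanishing on some dense open set. By \cite[8.2.8]{hodge3}, $N$ is the sum of the Gysin images of $H^1$ of desingularized divisors. Cutting these by $n-3$ hyperplanes shows that $h^{n-3}N\subseteq N^{n-2}H^{2n-3}(X)$. Therefore $K(X)$ is orthogonal to $N$ for the form $\int\alpha\cup\beta\cup h^{n-3}$.

As $N$ contains $hH^1(X)$, it is the orthogonal sum of $hH^1(X)$ and a Hodge substructure of the primitive cohomology. The form is nondegenerate on both summands by the Hodge--Riemann relations. Hence $K(X)\cap N=0$.
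\end{proof}

\begin{cor}\label{cor:rc}
If $X$ is rationally connected, then $K(X)=0$.
\end{cor}

\begin{proof}
In this case $H^3(X)=N^1H^3(X)$ by \cite{bs}.
\end{proof}

For the rest of this section, $f:X\to B$ is a surjective morphism of smooth projective varieties with connected fibres. Let $U\subseteq B$ be a dense open set over which $f$ is smooth, let $F$ be a fibre over $U$, and put $R^i=R^if_*\Q|_U$. A class $\alpha\in H^3(X)$ which vanishes on $F$ has a Leray class $\alpha_1\in H^1(U,R^2)$.

\begin{lemma}\label{lemma:leray}
Suppose that $\alpha\in K(X)$ vanishes on $F$.
\begin{enumerate}
\item If $\Gamma\to U$ is a morphism from a curve, and $\lambda:R^2|_\Gamma\to\Q(-1)$ is a morphism of variations of Hodge structure, then $\lambda(\alpha_1)=0$ in $H^1(\Gamma)$.
\item If $R^2=A\oplus V$ as variations of Hodge structure, with $A$ of type $(1,1)$, then the component of $\alpha_1$ in $H^1(U,A)$ is zero.
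\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we are free to replace $\Gamma$ by any curve dominating it, because pullback is injective on $H^1$. On each fibre, $\lambda$ is the class of a one-cycle by hard Lefschetz and the Lefschetz $(1,1)$ theorem. The relative Hilbert scheme has countably many components, so after such a replacement $\lambda$ is the class of a relative one-cycle over $\Gamma$. Let $Z$ be its closure in $\bar\Gamma\times X$. The multiplicativity of the Leray spectral sequence gives $Z^*\alpha|_\Gamma=\pm\lambda(\alpha_1)$, and this vanishes by lemma \ref{lemma:corr}.

In (2), $A$ has finite monodromy, so it becomes constant on a finite \'etale cover $U'\to U$. By the Lefschetz theorem, there is a curve $\Gamma\subseteq U'$ with $H^1(U')\to H^1(\Gamma)$ injective. Now apply (1) to the coordinates of $A|_\Gamma$.
\end{proof}

\begin{lemma}\label{lemma:descend}
Suppose that $H^1(F)=0$, and that every $\alpha\in K(X)$ vanishes on $F$ and satisfies $\alpha_1=0$. Then $K(X)=f^*K(B)$.
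\end{lemma}

\begin{proof}
Let $d=\dim F$, and set $\rho(\alpha)=f_*(h^d\cup\alpha)/\int_Fh^d$. This is a left inverse to $f^*$, and it commutes with restriction to $U$. Given a surface $g:\Sigma\to B$, the map $g^*\rho$ is induced by a two dimensional cycle on $\Sigma\times X$. So $\rho(K(X))\subseteq K(B)$ by lemma \ref{lemma:corr}.

For $\alpha\in K(X)$, the class $\alpha'=\alpha-f^*\rho(\alpha)$ is therefore invisible, and $\rho(\alpha')=0$. Since $R^1=0$, the hypotheses and the Leray spectral sequence show that $\alpha'|_{f^{-1}U}=f^*\beta$ for some $\beta\in H^3(U)$. Then $\beta=\rho(\alpha')|_U=0$. Thus $\alpha'=0$ by lemma \ref{lemma:open}.
\end{proof}

\section{Extensions and Hodge loci}

All variations of mixed Hodge structure will be graded polarizable and admissible, and will carry a lattice. This is the case for the relative cohomology of a family of smooth projective pairs. Let $M$ be a smooth connected variety, and let
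\begin{equation}\label{eq:ext}
0\to V\to E\to Q\to 0
\end{equation}
be an exact sequence of such variations on $M$. We assume that $V$ is pure of type $\{(2,0),(1,1),(0,2)\}$ and that $Q$ is pure of weight $3$.

Given a flat section $\gamma$ of $E_\C^\vee$ over a small ball, let $Z(\gamma)$ be the analytic set where $\gamma$ annihilates $F^2E$. Define $Z(\lambda)$ in the same way for a flat section $\lambda$ of $V_\C^\vee$. When $\lambda$ is rational, $Z(\lambda)$ is the locus where it is a Hodge class. By the theorem of Cattani, Deligne and Kaplan \cite{cdk}, $Z(\lambda)$ is then isomorphic to an analytic open subset of an algebraic variety which is finite over $M$, and over which $\lambda$ extends to a global Hodge class.

By a {\em Hodge curve}, we mean a morphism $\Gamma\to M$ from a curve together with a morphism of variations $\lambda:V|_\Gamma\to\Q(-1)$. We say that $E$ {\em splits along} $(\Gamma,\lambda)$ if the pushout
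$$0\to\Q(-1)\to\lambda_*E\to Q|_\Gamma\to0$$
splits as a sequence of local systems.

\begin{lemma}\label{lemma:lift}
Let $m\in M$, and let $\lambda$ be a real functional on $V_m$ annihilating $F^2V_m$. Then $\lambda$ has a unique real extension $\gamma(m,\lambda)$ to $E_m$ annihilating $F^2E_m$, and this depends continuously on $(m,\lambda)$. If $E$ splits along a Hodge curve $(\Gamma,\lambda)$, then $m\mapsto\gamma(m,\lambda)$ is flat on $\Gamma$.
\end{lemma}

\begin{proof}
Any real extension of $\lambda$ induces a functional on $F^2E_m/F^2V_m=F^2Q_m$. As $Q_{m,\C}=F^2\oplus\overline{F^2}$, the restriction map $Q_{m,\R}^\vee\to(F^2Q_m)^\vee$ is bijective. So there is exactly one way to correct the extension. This gives existence, uniqueness and continuity.

Suppose that $E$ splits along $(\Gamma,\lambda)$. By the theorem of the fixed part \cite[4.19]{sz}, the largest constant quotient $E'$ of the local system $\lambda_*E$ is a constant variation of mixed Hodge structure. The splitting shows that $\Q(-1)$ injects into $E'$. Applying the first paragraph to $E'$ produces a flat real extension of $\lambda$ annihilating $F^2$. By uniqueness, it is $\gamma(m,\lambda)$.
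\end{proof}

When $h^{2,0}(V)=1$, a first order calculation already shows that there are enough Hodge curves to detect an extension.

\begin{prop}\label{prop:k3}
Suppose that $Q$ is constant, that $h^{2,0}(V)=1$, and that the period map of $V$ has generic rank at least $2$. If $E$ splits along every Hodge curve, then \eqref{eq:ext} splits as a sequence of local systems.
\end{prop}

\begin{proof}
After shrinking $M$, we can assume that the rank is at least $2$ everywhere. Work on a small ball, and let $\sigma$ generate $F^2V$. Fix $\omega\in F^2Q$, and lift it to a holomorphic section $w$ of $F^2E$. Since $\omega$ is flat, Griffiths transversality shows that $\nabla w$ is a one-form with values in $F^1V$. The same is true of $\nabla\sigma$. We claim that
\begin{equation}\label{eq:wedge}
\lambda(\nabla w)\wedge\lambda(\nabla\sigma)=0\quad\text{at }m
\end{equation}
for every point $m$ and every real $\lambda\in V_m^\vee$ with $\lambda(\sigma(m))=0$. We can assume that $\lambda(\nabla\sigma)=d\lambda(\sigma)$ is nonzero at $m$, so that $Z(\lambda)$ is a smooth hypersurface near $m$.

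First suppose that $\lambda$ is rational. Any vector $v$ tangent to $Z(\lambda)$ at $m$ is tangent to a Hodge curve $(\Gamma,\lambda)$. Along $\Gamma$, we have a flat extension $\gamma$ of $\lambda$ with $\gamma(w)=0$ by lemma \ref{lemma:lift}. Differentiating gives $\lambda(\nabla_vw)=0$, which is \eqref{eq:wedge}. In general, choose rational $\lambda_k\to\lambda$. The functions $\lambda_k(\sigma)$ have zeros $m_k\to m$, and \eqref{eq:wedge} follows in the limit.

Reducing $\nabla w$ and $\nabla\sigma$ modulo $F^2V$ gives linear maps $a,b:(V_m^{1,1})^\vee\to T_m^*M$, where $b$ has rank at least $2$. By \eqref{eq:wedge}, the coordinates of these maps satisfy $a_ib_j=a_jb_i$ on real vectors, and hence identically. Two of the linear forms $b_i$ are independent, so $a=cb$ for a unique scalar $c$, which is holomorphic in $m$. After replacing $w$ by $w-c\sigma$, we have $\nabla w=\eta\otimes\sigma$ for some one-form $\eta$. The equation $\nabla^2w=0$ gives $\eta\wedge b(\lambda)=0$ for all $\lambda$. Using the rank of $b$ once more, we get $\eta=0$.

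So $\omega$ has a local flat lift in $F^2E$. This lift is unique, because $F^2V$ has no nonzero flat sections. The local lifts therefore patch. Their conjugates lift $\overline{F^2Q}$, and so \eqref{eq:ext} splits over $\C$, and hence over $\Q$.
\end{proof}

\section{Surfaces in a moving threefold}

In this section, $g:\Y\to C$ is a smooth projective family of Calabi--Yau threefolds $Y_t$ over a curve, whose Kodaira--Spencer map is not identically zero. Write $R^3=R^3g_*\Q$, and fix a nonzero subvariation of Hodge structure $Q\subseteq R^3$.

Let $H$ be a high power of a relatively ample line bundle. Let $M\to C$ be the variety whose fibre $M_t$ consists of the smooth surfaces in the linear system $|H|$ on $Y_t$. For such a surface $S=S_m\subset Y_t$, put $V_m=H^2(S)/H^2(Y_t)$. We can identify this with the vanishing cohomology, so it carries a nondegenerate quadratic form. We write $q$ for the dual form on $V^\vee$. Since $H^3(S)=0$, there is an exact sequence
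$$0\to V_m\to H^3(Y_t,S)\to H^3(Y_t)\to0.$$
Taking the preimage $E$ of $Q$ gives an extension \eqref{eq:ext} on $M$. By adjunction $K_S=H|_S$, so that
$$p:=h^{2,0}(V)=h^0(Y_t,H)-1.$$
The argument rests on the resulting count:
\begin{equation}\label{eq:count}
\dim M_t=p=\operatorname{rank}F^2V,\qquad\dim M=p+1\le\operatorname{rank}F^2E.
\end{equation}

\begin{lemma}\label{lemma:torelli}
The period map of $V$ is an immersion on a dense open subset of $M$.
\end{lemma}

\begin{proof}
It is enough to find one point where it is an immersion. Choose $Y=Y_t$ where the Kodaira--Spencer map is nonzero, and let $m\in M_t$ correspond to $S$. The exact sequence
$$0=H^0(T_Y)\to H^0(N_{S/Y})\to H^1(T_Y(-\log S))\to H^1(T_Y)$$
shows that $T_mM$ injects into $H^1(T_Y(-\log S))$. This in turn injects into $H^1(T_S)$, because $H^1(T_Y(-S))=0$ for $H$ sufficiently ample. Finally, smooth members of a sufficiently ample linear system satisfy the infinitesimal Torelli theorem by Green \cite{green}.
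\end{proof}

From now on, fix a point $m$ in this open set at which the Mumford--Tate groups of $E$ and $V$ are the generic ones. Let $t\in C$ be its image. By the {\em monodromy group} of a local system, we mean the identity component of the Zariski closure of the image of $\pi_1$. The monodromy group $G_Q$ of $Q$ is semisimple \cite[4.2.9]{hodge2}; it may be trivial.

\begin{lemma}\label{lemma:mono}
The monodromy group of $V$ on $M_t$ is $SO(V_m)$. The monodromy group $G$ of $E$ on $M$ consists of all automorphisms of $E_m$ which preserve $V_m$ and induce an element of $SO(V_m)\times G_Q$. In other words, there is an exact sequence
$$1\to\Hom(Q_m,V_m)\to G\to SO(V_m)\times G_Q\to1.$$
\end{lemma}

\begin{proof}
By Deligne \cite[4.4.1]{weil2}, the monodromy on the vanishing cohomology is either finite or Zariski dense in the orthogonal group. Lemma \ref{lemma:torelli} rules out the first possibility. This proves the first statement. Note that $\dim V_m\ge2p\ge8$, so $SO(V_m)$ is almost simple and acts absolutely irreducibly.

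Next we check that $H^3(Y,S)$ has no nonzero $\pi_1(M_t)$-invariants, where $Y=Y_t$ and $S=S_m$. Choose a Lefschetz pencil $\tilde Y\to\PP^1$ with smooth fibres $S$ and $S_\infty$. The Lefschetz thimbles form a basis of $H_3(\tilde Y-S_\infty,S)$. This surjects onto $H_3(\tilde Y,S)$ because $H_1(S_\infty)=0$. The latter surjects onto $H_3(Y,S)$, because $H_3(\tilde Y)\to H_3(Y)$ is onto and the vanishing cycles span the kernel of $H_2(S)\to H_2(Y)$ (see \cite[chap. 2]{voisin-book}). Thus the thimbles span $H_3(Y,S)$. The local monodromy at a node reverses the sign of the vanishing cycle, and therefore of the thimble that it bounds. So an invariant class vanishes on every thimble, and is zero.

Let $G_t$ be the monodromy group of $E$ on $M_t$. The space $E_m^{G_t}$ is stable under $\pi_1(M_t)$, and it embeds in the trivial representation $Q_m$. So it vanishes by the previous paragraph. The kernel of $G_t\to SO(V_m)$ is an $SO(V_m)$-submodule of $\Hom(Q_m,V_m)$, and so equals $\Hom(Q_m/Q',V_m)$ for some subspace $Q'$. On the preimage of $Q'$ in $E_m$, the group $G_t$ acts through $SO(V_m)$. By complete reducibility, $Q'$ lifts to $E_m^{G_t}=0$. Therefore $G\supseteq G_t\supseteq\Hom(Q_m,V_m)$. As $G$ surjects onto $G_Q$, the lemma follows.
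\end{proof}

We recall the Ax--Schanuel theorem in the form that we need. Let $E$ be any variation of mixed Hodge structure on a smooth connected variety $N$ with base point $m$, and let $G$ be its monodromy group. After passing to a finite \'etale cover, the image of $\pi_1$ lies in $G$. Consider the algebraic variety of pairs $(x,\phi)$, with $x\in N$ and $\phi:E_{m,\C}^\vee\to E_{x,\C}^\vee$ an isomorphism. Parallel transport of the identity sweeps out a leaf $\LL$, whose Zariski closure $P$ is a principal $G$-bundle over $N$. The following is due to Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{bcfn} and to Bakker and Tsimerman \cite{bt}; see also \cite{gk}.

\begin{thm}[Ax--Schanuel]\label{thm:as}
Let $W\subseteq P$ be a closed irreducible subvariety, and let $\mathcal U$ be an irreducible analytic component of $W\cap\LL$ with
$$\dim W<\dim\mathcal U+\dim G.$$
Then the image of $\mathcal U$ lies in a closed irreducible subvariety $N'\subset N$ on whose smooth locus the monodromy group of $E$ is strictly smaller than $G$.
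\end{thm}

(The groups below have perfect Lie algebras, so they are sparse, as required in \cite{bcfn}.)

\begin{prop}\label{prop:isolated}
Let $\gamma\in E_{m,\C}^\vee$, and suppose that its restriction $\lambda$ to $V_m$ satisfies $q(\lambda)\ne0$. Then
\begin{enumerate}
\item $m$ is an isolated point of $Z(\lambda)\cap M_t$;
\item $m$ is an isolated point of $Z(\gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove (1) first and then (2), by the same argument. For (2), we take $N=M$. For (1), we take $N=M_t$ and replace $(E,Q,\gamma)$ by $(V,0,\lambda)$. In both cases the group $G$ is described by lemma \ref{lemma:mono}, and $r=\operatorname{rank}F^2E\ge\dim N$ by \eqref{eq:count}. Let
$$W=\{(x,\phi)\in P\mid\phi(\gamma)\text{ annihilates }F^2E_x\}.$$
This is Zariski closed, since the Hodge filtration is algebraic.

The group $SO(V_m)$ is transitive on the functionals with a given nonzero value of $q$, and $\Hom(Q_m,V_m)$ is transitive on the extensions of $\lambda$ to $E_m$. So $\phi\mapsto\phi(\gamma)$ maps the fibre $P_x$ onto the hypersurface
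$$\{\gamma'\in E_{x,\C}^\vee\mid q(\gamma'|_{V_x})=q(\lambda)\},$$
with fibres of constant dimension. This hypersurface misses the origin. It therefore meets the linear subspace $(F^2E_x)^\perp$ in codimension $r$, if at all. Consequently
$$\dim W\le\dim N+\dim G-r\le\dim G.$$

Suppose that $Z(\gamma)$ has a positive dimensional component through $m$. This lifts to $W\cap\LL$. By theorem \ref{thm:as}, it lies in an irreducible subvariety $N'\subset N$ with monodromy group $G'\ne G$. We can compute $G'$ on a desingularization of $N'$, at a point over $m$. The Mumford--Tate group of $E_m$ is generic for $N$, and hence also for $N'$. By Andr\'e's theorem \cite[thm 1]{andre-mt}, both $G$ and $G'$ are normal subgroups of it. In particular, $G'$ is normal in $G$.

The period map of $V$ is an immersion at $m$, so it is not constant on $N'$. Thus $V$ has infinite monodromy on $N'$, and $G'$ surjects onto the almost simple group $SO(V_m)$. This is already a contradiction in case (1).

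In case (2), statement (1) shows that $N'$ is not contained in $M_t$. So it dominates $C$, and $G'$ also surjects onto $G_Q$. A connected normal subgroup of a semisimple group is a product of simple factors. Therefore $G'$ surjects onto $SO(V_m)\times G_Q$. Taking commutators with $\Hom(Q_m,V_m)$, we see that $G'$ contains $(s-1)\circ u$ for all $s\in SO(V_m)$ and $u\in\Hom(Q_m,V_m)$. These elements span $\Hom(Q_m,V_m)$. Hence $G'=G$, which is again a contradiction.
\end{proof}

Let $\Gamma\to C$ be a dominant morphism of curves, and let $Z$ be a relative one-cycle on $\Y_\Gamma=\Y\times_C\Gamma$ which is homologically trivial on the fibres. The fundamental class of $Z$ then has a Leray class
$$[Z]_1\in H^1(\Gamma,(R^3)^\vee).$$

\begin{thm}\label{thm:cycles}
Let $\Y\to C$ be a smooth projective family of Calabi--Yau threefolds over a curve, whose Kodaira--Spencer map is not identically zero. For every nonzero subvariation $Q\subseteq R^3$, there is a pair $(\Gamma,Z)$ as above such that $[Z]_1$ has nonzero image in $H^1(\Gamma,Q^\vee)$.
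\end{thm}

\begin{proof}
It suffices to find a Hodge curve $(\Gamma,\lambda)$ in $M$, dominating $C$, along which $E$ does not split. Indeed, $\lambda$ is then a family of Hodge classes in the kernel of $H_2(S)\to H_2(Y)$. After replacing $\Gamma$ by a curve dominating it, $\lambda$ is the class of a relative divisor $Z$ on the surfaces. By the Gysin sequence, $[Z]_1$ is, up to sign, the image of $\lambda$ under the connecting map of
$$0\to H_3(Y)\to H_3(Y,S)\to V^\vee\to0,$$
viewed as a sequence of local systems on $\Gamma$. So its image in $H^1(\Gamma,Q^\vee)$ is the class of $\lambda_*E$, up to sign.

Assume then that $E$ splits along every Hodge curve dominating $C$. We have $V_m^{1,1}\ne0$ by lemma \ref{lemma:torelli}. Choose a nonzero real $\lambda\in V_m^\vee$ annihilating $F^2V_m$. The Hodge--Riemann relations give $q(\lambda)\ne0$. Let $\gamma=\gamma(m,\lambda)$.

By proposition \ref{prop:isolated} (1), we can choose a coordinate neighbourhood $D\times\Omega$ of $m$, with $D\subset C$ a disk and $\Omega\subset\C^p$ a ball, such that $Z(\lambda)$ meets $\{t\}\times\bar\Omega$ only at $m$, and misses $\bar D\times\partial\Omega$. Choose rational $\lambda_k\to\lambda$. For large $k$, the set $Z(\lambda_k)$ also misses $\bar D\times\partial\Omega$, so it is proper and finite over $D$. It is nonempty, because an isolated zero of $p$ holomorphic functions of $p$ variables persists under small perturbations. As it is defined by $p$ equations in $p+1$ variables, each of its irreducible components is an analytic curve mapping onto $D$. Let $\Gamma_k$ be one of these.

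By \cite{cdk}, $\Gamma_k$ is a branch of a Hodge curve, and this curve dominates $C$. Lemma \ref{lemma:lift} therefore gives a flat section $\gamma_k$ of $E_\R^\vee$ on $D\times\Omega$, extending $\lambda_k$, with $\Gamma_k\subseteq Z(\gamma_k)$. Pick $m_k\in\Gamma_k$ over $t$. Then $m_k\to m$, and so
$$\gamma_k=\gamma(m_k,\lambda_k)\to\gamma.$$
For each $t'\in D$, the points of $\Gamma_k$ over $t'$ accumulate at a point of $Z(\gamma)$ over $t'$. As $t'\to t$, these points tend to $m$, since $Z(\gamma)\subseteq Z(\lambda)$. So $m$ is not isolated in $Z(\gamma)$. This contradicts proposition \ref{prop:isolated} (2).
\end{proof}

\section{GHC for total spaces}

\begin{thm}\label{thm:total}
Let $f:X\to B$ be a surjective morphism of smooth projective varieties with connected general fibre $F$. Suppose that one of the following holds.
\begin{enumerate}
\item $F$ is a Calabi--Yau threefold, and the Kodaira--Spencer map is not identically zero.
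\item $H^1(F)=H^3(F)=0$, $h^{2,0}(F)=1$, and the period map for $H^2(F)$ has generic rank at least $2$.
\end{enumerate}
Then $K(X)=f^*K(B)$. In particular, GHC holds for $X$ in degree $2\dim X-3$ if and only if it holds for $B$ in degree $2\dim B-3$.
\end{thm}

The fibres in (2) may be K3 surfaces, regular surfaces with $p_g=1$, or deformations of Hilbert schemes of K3 surfaces.

\begin{proof}
We check the hypotheses of lemma \ref{lemma:descend}.

In case (1), choose a curve $C\subseteq U$ along which the Kodaira--Spencer map is nonzero. The restrictions of invisible classes to the fibres form a constant subvariation $Q\subseteq R^3|_C$. Suppose that $Q\ne0$. Let $(\Gamma,Z)$ be given by theorem \ref{thm:cycles}, and let $\bar Z$ be the closure of $Z$ in $\bar\Gamma\times X$. There is an $\alpha\in K(X)$ whose contraction with $[Z]_1$ is nonzero in $H^1(\Gamma)$. But this contraction is $\pm\bar Z^*\alpha|_\Gamma$, which vanishes by lemma \ref{lemma:corr}. So invisible classes vanish on $F$. Since $R^2$ has type $(1,1)$, their Leray classes vanish by lemma \ref{lemma:leray} (2).

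In case (2), all classes of degree $3$ vanish on $F$. Write $R^2=A\oplus V$, where $A$ is the constant subvariation given by the image of $H^2(X)$. As the line $H^{2,0}(F)$ moves, $A$ has type $(1,1)$. So the $A$-component of $\alpha_1$ vanishes for $\alpha\in K(X)$, by lemma \ref{lemma:leray} (2). The exact sequences
$$0\to V_b\to H^3(X,f^{-1}b)\to H^3(X)\to0,\qquad b\in U,$$
restrict to an extension $E$ of the constant variation $K(X)$ by $V$. Up to sign, its class in $\Hom(K(X),H^1(U,V))$ sends $\alpha$ to the $V$-component of $\alpha_1$. By lemma \ref{lemma:leray} (1), $E$ splits along every Hodge curve. So it splits by proposition \ref{prop:k3}, and $\alpha_1=0$.
\end{proof}

\begin{cor}\label{cor:base}
With $f$ as in the theorem, suppose that $\dim B\le2$ or that $B$ is rationally connected. Then $K(X)=0$. Thus, with $n=\dim X$, GHC holds for $X$ in degree $2n-3$, and the Abel--Jacobi map on algebraically trivial one-cycles is onto $J^{2n-3}(X)$. This applies in particular whenever $X$ is a fourfold.
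\end{cor}

\begin{proof}
We have $K(B)=0$, either trivially or by corollary \ref{cor:rc}.
\end{proof}

By a Calabi--Yau manifold of dimension $n\ge4$, we mean a simply connected smooth projective variety with trivial canonical bundle and $h^{i,0}=0$ for $0<i<n$.

\begin{cor}\label{cor:cy}
Let $X$ be a Calabi--Yau manifold of dimension $n\ge4$, with a morphism onto a projective variety whose general fibres are either Calabi--Yau threefolds, or K3 surfaces with at least two moduli. Then $K(X)=0$, and GHC holds for $X$ in degree $2n-3$.
\end{cor}

\begin{proof}
Koll\'ar and Larsen \cite{kl} have shown that a variety of dimension less than $n$ which is rationally dominated by $X$ is rationally connected. This applies to the base. We can desingularize the base and modify $X$ accordingly, since $K(X)$ injects into $K$ of any smooth model over $X$. Corollary \ref{cor:base} then covers every case except that of threefold fibres with vanishing Kodaira--Spencer map.

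In that case, $f^{-1}U\cong(F\times U')/\Pi$, where $U'\to U$ is a connected Galois cover with finite group $\Pi\subseteq\operatorname{Aut}(F)$. So $X$ rationally dominates $F/\Pi$, which must be rationally connected. By \cite{bs}, every class in $H^3(F)^\Pi$ vanishes on a dense open subset of $F$. The restriction of $\alpha\in K(X)$ to $F$ is invariant and invisible, so it is zero by lemma \ref{lemma:open}. We conclude by lemmas \ref{lemma:leray} (2) and \ref{lemma:descend}.
\end{proof}

\begin{cor}
Let $X$ and $X'$ be varieties of dimensions $n$ and $n'$, each of which is either as in one of the last two corollaries, or a smooth projective surface. Then all Hodge classes in $H^{2n-3}(X)\otimes H^{2n'-3}(X')$ are algebraic on $X\times X'$.
\end{cor}

\begin{proof}
Such a class is the Gysin image of a Hodge class in $H^1(\Sigma)\otimes H^1(\Sigma')$, for some possibly disconnected surfaces $\Sigma$ and $\Sigma'$. The Lefschetz $(1,1)$ theorem applies on $\Sigma\times\Sigma'$.
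\end{proof}

\section{Application to Calabi--Yau threefolds}

We will use the following facts from \cite{andre}. Motivated cycles are obtained from algebraic cycles by adjoining the Lefschetz involutions. They are absolute Hodge, and they are algebraic if the Lefschetz standard conjecture holds for all smooth projective varieties. The corresponding motives form a semisimple Abelian category in which K\"unneth decompositions exist, and on which cohomology is exact and faithful.

The pieces of $H^3$ considered in this section need not be constant.

\begin{thm}\label{thm:motivated}
Let $\Y\to C$ be a smooth projective family of Calabi--Yau threefolds over a curve, whose Kodaira--Spencer map is not identically zero. Let $\pi:\T\to C$ be any smooth projective family. Then for every $t\in C$, every monodromy invariant Hodge class in $H^3(Y_t)\otimes H^1(T_t)$ is motivated.
\end{thm}

\begin{proof}
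Write $R^1=R^1\pi_*\Q$, and let $X$ be a smooth projective compactification of $\Y\times_C\T$. Let $I\subseteq H^3(Y_t)\otimes H^1(T_t)$ be the space of invariants. By Deligne's theorem \cite[4.1.1]{hodge2}, $I$ is the intersection of this K\"unneth summand with the image of $H^4(X)$. So $I$ is a submotive, and so is its preimage $\tilde I\subseteq H^4(X)$.

Take a pair $(\Gamma,Z)$ of the kind described before theorem \ref{thm:cycles}. We can assume that $\Gamma$ is affine. Contraction with $[Z]_1$ gives a map
$$\phi_Z:I\to H^1(\Gamma,R^1)\subseteq H^2(\T_\Gamma).$$
Let $\bar\T_\Gamma$ be a smooth projective compactification of $\T_\Gamma$, and let $P_Z$ be the image of $H^2(\bar\T_\Gamma)$ in $H^2(\T_\Gamma)$. This is a motive, being the quotient of $H^2(\bar\T_\Gamma)$ by the classes of the boundary divisors. The cycle $Z\times_\Gamma\T_\Gamma$ maps to $X$, and it maps properly to $\T_\Gamma$. Taking closures, we get an algebraic correspondence
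$$H^4(X)\to H^2(\bar\T_\Gamma)(-1)\to P_Z(-1).$$
Since $Z$ is homologically trivial on the fibres, the multiplicativity of the Leray spectral sequence shows that its restriction to $\tilde I$ is the composite of $\tilde I\to I$ with $\pm\phi_Z$. Therefore $\phi_Z$ is a morphism of motives $I\to P_Z(-1)$.

Let $I_0$ be the intersection of the kernels of all the $\phi_Z$. It is a Hodge substructure of $I$, so the image $Q$ of $I_0\otimes(R^1)^\vee\to R^3$ is a subvariation. The dual map $Q^\vee\to I_0^\vee\otimes R^1$ is a split injection of local systems by semisimplicity. It follows that every $[Z]_1$ has zero image in $H^1(\Gamma,Q^\vee)$. By theorem \ref{thm:cycles}, we have $Q=0$, and thus $I_0=0$.

So finitely many of the $\phi_Z$ embed $I$ in $\bigoplus P_Z(-1)$, and this embedding of motives has a left inverse. We finish by transferring Hodge classes along it, as in \cite[lemma 4.2]{arapura}. A Hodge class in $I$ maps to a Hodge class in each $P_Z$, which is the class of a divisor by the Lefschetz $(1,1)$ theorem. Applying the left inverse shows that the original class is motivated.
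\end{proof}

\begin{cor}\label{cor:levelone}
With $\Y\to C$ as above, let $L\subseteq R^3$ be a subvariation of level one. Then for each $t\in C$, there is a smooth projective curve $T$ and a motivated correspondence $H^1(T)(-1)\to H^3(Y_t)$ with image $L_t$.
\end{cor}

\begin{proof}
By \cite[4.4.3]{hodge2}, there is a projective Abelian scheme $\pi:A\to C$ with $(R^1\pi_*\Q)^\vee\cong L(2)$. The inclusion of $L$ is then an invariant Hodge class in $H^3(Y_t)\otimes H^1(A_t)$. It is motivated by the theorem, and it maps $H_1(A_t)$ onto $L_t$. Take for $T$ a curve in $A_t$ such that $H_1(T)\to H_1(A_t)$ is surjective.
\end{proof}

\begin{cor}\label{cor:countable}
Up to isomorphism, all but countably many Calabi--Yau threefolds $Y$ have the following properties.
\begin{enumerate}
\item The largest level one substructure of $H^3(Y)$ is the image of $H^1$ of a smooth projective curve under a motivated correspondence.
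\item For every smooth projective curve $T$, all Hodge classes on $Y\times T$ are motivated, and hence absolute Hodge.
\item The Lefschetz standard conjecture, for all smooth projective varieties, implies GHC for $Y$.
\end{enumerate}
\end{cor}

\begin{proof}
The moduli stack of polarized Calabi--Yau threefolds is a countable union of Deligne--Mumford stacks of finite type. So there are countably many smooth projective families, with injective Kodaira--Spencer maps, which together contain every Calabi--Yau threefold. Let $Y=Y_s$ be a member of one of them, and let $e$ be a Hodge projector onto the largest level one substructure of $H^3(Y)$.

Only countably many pairs $(s,e)$ are isolated in the locus of Hodge classes of $\operatorname{End}(R^3)$. For any other pair, \cite{cdk} provides a curve $C$ with a nonconstant map to the base, passing through $s$, over which $e$ extends to an endomorphism of the variation $R^3$. Its image has constant Hodge numbers, so it has level one. Now (1) follows from corollary \ref{cor:levelone}, and (3) follows from (1).

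For (2), the even cohomology of $Y$ and of $T$ is algebraic, so we need only consider a Hodge class in $H^3(Y)\otimes H^1(T)$. This defines a morphism $H^1(T)(-1)\to H^3(Y)$, whose image lies in the largest level one substructure. It therefore factors as a morphism of Hodge structures from $H^1(T)$ to $H^1$ of the curve in (1), followed by the correspondence in (1). The first map is algebraic by the Lefschetz $(1,1)$ theorem.
\end{proof}

\end{document}
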